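\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bb}{\mathsf b}
\newcommand{\ww}{\mathsf w}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\mathfrak s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\arcsinh}{arcsinh}

\begin{document}

\title[Dimer models with a line defect]{Height fluctuations in periodic dimer models with a line defect of arbitrary period}
\author{Claude}
\date{Autonomous unpublished manuscript}

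\begin{abstract}
We consider a periodic planar bipartite dimer model in a liquid phase and change its weights in an arbitrary periodic way along a line. For every such graph and defect we find the scaling limit of the height function. It depends on one number $T\in(0,1]$, which is a ratio of finite determinants. For $T=1$ it is the Gaussian free field. For $T<1$ it is a non-Gaussian field, invariant under real M\"obius maps, with the correlations predicted in physics for a marginal impurity.

We have $T=1$ unless the mean height change over a period of the defect is an integer, and in that case $T<1$ for generic weights, however weak the defect. For domino tilings with weight $a$ on each domino crossing a grid line, $T=4a^2/(1+a^2)^2$.
\end{abstract}

\maketitle

\section{Introduction}

A dimer cover of a graph is a set of edges covering every vertex exactly once. Given positive weights on the edges, the dimer model chooses a cover with probability proportional to the product of the weights of its edges. On a planar bipartite graph a cover is encoded by a height function on the faces, so the model describes a random surface. The square and hexagonal lattices give domino and lozenge tilings.

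Kenyon \cite{Ken01} proved that the height function of uniform domino tilings converges to the Gaussian free field. For doubly periodic weights Kenyon, Okounkov and Sheffield \cite{KOS} divided the ergodic Gibbs measures into frozen, liquid and gaseous phases, and the free field is the universal description of the liquid phase. It has since been obtained for interacting dimers \cite{GMT}, periodically weighted plane partitions \cite{Ahn} and tilings of polygons \cite{Hua}, among many other cases.

In this paper we ask what becomes of the free field when the weights are changed, by an amount of order one, along a single line. The simplest example is a domino tiling in which each domino crossing a given grid line has weight $a$. A line is the borderline case: edge correlations decay like the inverse square of the distance, so the perturbation has the same strength on all scales. For the Ising model a defect line is known to produce continuously varying exponents \cite{Bar}.

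There is a prediction for the answer. Dimers are free fermions, and the defect is the world line of an impurity. Kane and Fisher \cite{KF} found that backscattering by an impurity is marginal for free fermions; see \cite{AHNS} for the version with non-crossing lines and a columnar pin. In terms of the height, backscattering is a cosine potential on the line, of exactly the critical period. The resulting conformal field theory was solved, at a physical level of rigor, by Callan, Klebanov, Ludwig and Maldacena \cite{CKLM} and by Polchinski and Thorlacius \cite{PT}. To our knowledge, convergence to it has not been proved for any dimer model.

We determine the limit for every periodic graph, every liquid phase and every periodic defect. There is a dichotomy. If the mean height change over one period of the defect is not an integer, the fluctuations do not feel the defect at all. If it is an integer, the defect is partly reflecting for generic weights, and the limit belongs to a one-parameter family of non-Gaussian fields. The example above produces the whole family.

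The main difficulty is that the Kasteleyn matrix is not self-adjoint, so scattering theory gives no control of it. A priori the defect could carry bound states, which would change the decay of correlations, and its transmission coefficient could be negative or infinite. We exclude this by repeating the defect periodically at a large distance. The spectral curve of the resulting model is a Harnack curve, so it meets each torus at most twice, and a bound state would produce a third intersection. The passage from the inverse Kasteleyn matrix to the height function follows the method of \cite{Ken01}.

Some weights with a distinguished direction have been treated before. Borodin and Shlosman \cite{BS} constructed Gibbs measures with weights varying arbitrarily from slice to slice, and Moulard and Toninelli \cite{MT} studied the free energy and edge correlations for random layers. Closest to our setting is the work of Shea \cite{Sh1,Sh2}, who computed correlation kernels and their asymptotics for particular interfaces in the square lattice. Non-Gaussian height fluctuations are known to arise from weights tuned with the mesh size, which give massive fields \cite{Chh,BMR}, and from the topology of the domain, which adds a random harmonic function \cite{CD}. Here the weights are fixed, the domain is the plane, and the limit is scale invariant.

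\section{Notation and summary of main results}
\label{sec:notation}

\textbf{The graph and the defect:}
Let $\Gamma$ be a connected planar bipartite graph on which $\Z^2$ acts by color-preserving translations with finite quotient, and let $\nu$ be positive periodic edge weights. A \emph{line defect} is a positive weight function $\tilde\nu$ which equals $\nu$ outside a strip of finite width and is invariant under some nonzero lattice translation along the strip. After passing to a sublattice and choosing a positively oriented basis, we assume that this translation is $(1,0)$. We fix a fundamental domain and call its translate by $(x,y)$ the cell $(x,y)$.

Fix periodic real Kasteleyn signs, and let $K(\ww,\bb)$ and $\tilde K(\ww,\bb)$ be the Kasteleyn matrices of $\nu$ and $\tilde\nu$. On functions with $f(\bb+(x,y))=z^xw^yf(\bb)$ the operator $K$ acts by a finite square matrix $K(z,w)$. Let $P(z,w)=\det K(z,w)$.

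\textbf{The liquid phase:}
We assume that $\nu$ is liquid, meaning that the origin is an interior point of the amoeba $\{(\log|z|,\log|w|):P(z,w)=0\}$. A magnetic field can be absorbed into $\nu$, so all liquid phases are included. By Theorem \ref{thm:KOS} below, the zeros of $P$ on the unit torus are $(z_1,w_1)$ and $(z_2,w_2)=(\bar z_1,\bar w_1)$, which may coincide in a node. Near them the curve $P=0$ consists of two holomorphic branches $w=w_j(z)$, with $w_2(z)=\overline{w_1(\bar z)}$. The numbers $\tau_j=z_jw_j'(z_j)/w_j$ are non-real and conjugate. We label the branches so that $\tau=\tau_1$ has positive imaginary part, and use the coordinate
$$\zeta=x+\tau y .$$
We write $\zeta^{(1)}=\zeta$, $\zeta^{(2)}=\bar\zeta$, $\sigma_1=1$ and $\sigma_2=-1$. We call $z_1,z_2$ the \emph{Fermi points}, and call the defect \emph{resonant} if $z_1=z_2$.

\textbf{The height function:}
Let $\mu_{N,M}$ be the dimer measure on the torus $\Gamma/(N\Z\times M\Z)$ carrying one copy of the defect. We will show that it converges to a measure $\mu$ when $M\to\infty$ and then $N\to\infty$. Write $\one_e$ for the indicator that $e$ is a dimer. The centered height changes by $\pm(\one_e-\mu(e))$ when a dual path crosses $e$, with the plus sign if the black vertex is on the left. Fix a face, and let $h(x,y)$ be the centered height at its translate by $(x,y)$. The rescaled height is
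$$h^\eps(x+\tau y)=h(\lfloor x/\eps\rfloor,\lfloor y/\eps\rfloor).$$
It is defined modulo constants, so we test it against smooth compactly supported two-forms $f$ of integral zero. Each of these is $dg$ for a smooth compactly supported one-form $g$.

\textbf{The limiting correlations:}
For $T\in(0,1]$ let
$$
C_T(\zeta,\zeta')=-\frac1{2\pi^2}
\begin{cases}
\log|\zeta-\zeta'|-(1-T)\log|\zeta-\overline{\zeta'}|,&\Im\zeta\,\Im\zeta'\ge0,\\
T\log|\zeta-\zeta'|,&\Im\zeta\,\Im\zeta'\le0.
\end{cases}
$$
Define rank one projections by
$$
\Pi_+=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad
\Pi_-=\begin{pmatrix}T&\sqrt{T(1-T)}\\\sqrt{T(1-T)}&1-T\end{pmatrix},\quad
E_1^\pm=\Pi_\pm,\quad E_2^\pm=1-\Pi_\mp .
$$
For $n\ge2$ and distinct non-real $\zeta_1,\dots,\zeta_n$, let $s_i$ be the sign of $\Im\zeta_i$ and put
\begin{equation}
\label{eq:Omega}
\Omega_n=-\frac1{(2\pi\ii)^n}\sum_{j\in\{1,2\}^n}\sum_{\varpi}
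\tr\bigl(E_{[1]}E_{[\varpi(1)]}\cdots E_{[\varpi^{n-1}(1)]}\bigr)
\prod_{i=1}^n\frac{\sigma_{j_i}\,d\xi_i}{\xi_i-\xi_{\varpi(i)}},
\end{equation}
where $\xi_i=\zeta_i^{(j_i)}$ and $E_{[i]}=E_{j_i}^{s_i}$. Here and below $\varpi$ runs over the $(n-1)!$ permutations with a single cycle, and terms with zero numerator are omitted. Thus $\Omega_n$ is a one-form in each variable. We write $\Omega_n(g_1,\dots,g_n)$ for the integral over $\C^n$ obtained by replacing each $d\xi_i$ with $g_i\wedge d\xi_i$. Direct computation gives $\Omega_2=d_{\zeta_1}d_{\zeta_2}C_T$.

\textbf{Main results:}
Definition \ref{def:T} attaches to each defect a transmission coefficient $T\in(0,1]$, and Theorem \ref{thm:measure} constructs the determinantal measure $\mu$. The central result is Theorem \ref{thm:main}: $h^\eps$ converges to a field $\Phi_T$ with covariance $C_T$ and higher cumulants $\Omega_n$, which is Gaussian only for $T=1$. Theorem \ref{thm:line} gives the logarithmic asymptotics of all cumulants of a height difference along the defect. Section \ref{sec:examples} shows that generic resonant defects have $T<1$ and computes $T$ for dominoes.

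\section{The inverse Kasteleyn matrix and its asymptotics}

Besides Kasteleyn's formulas (see \cite{Ken97,KOS}), we use the following results.

\begin{theorem}[\cite{KOS}, Sections 3 and 5; see \cite{Mik,MR} for Harnack curves]
\label{thm:KOS}
Let $P$ be the characteristic polynomial of any positive doubly periodic weights on $\Gamma$.
\begin{enumerate}
\item[(a)] The curve $P=0$ is a Harnack curve. In particular it meets each torus $|z|=r$, $|w|=\rho$ in at most two points. Over an interior point of the amoeba the intersection is either a pair of conjugate smooth points, at which $zP_z/(wP_w)$ is finite and non-real, or a real node with non-real tangents.
\item[(b)] The mean of $\log|P|$ over the unit torus equals $\lim n^{-2}\log Z_n$, where $Z_n$ is the partition function of the torus made of $n\times n$ fundamental domains.
\end{enumerate}
\end{theorem}

Changing the radii of the torus amounts to changing the weights. Hence (b) implies:
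\begin{itemize}
\item[(c)] If the weights in a fundamental domain are multiplied by factors $c_e$, the mean of $\log|P|$ over any torus changes by at most $\sum_e|\log c_e|$.
\end{itemize}

\subsection{The residues at the zeros of $P$}

\begin{lemma}
\label{lem:residue}
There are column vectors $u_j(z)$ and row vectors $v_j(z)$, holomorphic near $z_j$, such that for $z\ne z_j$ the residue of $K(z,w)^{-1}dw/w$ at $w_j(z)$ is $u_jv_j$. They are right and left null vectors of $K(z,w_j(z))$, and $u_2(z)=\overline{u_1(\bar z)}$, $v_2(z)=\overline{v_1(\bar z)}$. If $(z_j,w_j)=(z_k,w_k)$, then at this point
\begin{equation}
\label{eq:flux}
v_k(w\partial_wK)u_j=\delta_{jk},\qquad v_k(z\partial_zK)u_j=-\delta_{jk}\tau_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be the adjugate of $K(z,w)$. The residue is $R_j=Q/(wP_w)$, evaluated on the branch. It has rank at most one and $KR_j=R_jK=0$. Jacobi's formula gives $\tr(R_j\,w\partial_wK)=1$ and $\tr(R_j\,z\partial_zK)=-\tau_j$. For smooth points this proves the lemma.

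At a node, $P_w$ has a simple zero along each branch, so $R_j$ is holomorphic provided that $Q(z_1,w_1)=0$. Granting this, differentiate $Ku_j=0$ and $v_kK=0$ along their branches. At the node we get $v_k(z\partial_zK+t\,w\partial_wK)u_j=0$ for both $t=\tau_j$ and $t=\tau_k$, which gives \eqref{eq:flux} for $j\ne k$.

Suppose then that $Q(z_1,w_1)=uv\ne0$ at a node, with real null vectors $u,v$. We claim that $u(\bb)v(\ww)\neq0$ for some edge $e=\ww\bb$ of $\Gamma/\Z^2$. If not, the edges meeting the support of $u$ and those meeting the support of $v$ form vertex-disjoint subgraphs of the torus. Take a connected component of each. Cycles in one have zero intersection number with cycles in the other, so the cycles of one of them, say of the component $H$ belonging to $u$, span a subgroup of rank at most one in the homology of the torus. There is thus a circle of unitary twists $(z,w)$ which are gauge trivial on $H$. For each of them $u|_H$ yields a null vector of $K(z_1z,w_1w)$. This contradicts (a) and proves the claim.

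Multiply $\nu(e)$ by $1+\delta$. Then $P$ becomes $P+\delta p$, where $p(z_1,w_1)$ is real and nonzero. At distance $r$ from the node on the unit torus, $P$ is a definite real quadratic form plus $O(r^3)$. For one of the two signs of $\delta$ we therefore have $\Re(\delta p/P)\ge c|\delta|r^{-2}$ near the node. The mean of $\log|1+\delta p/P|$ is then at least $c'|\delta|\log(1/|\delta|)-C|\delta|$, contradicting (c) for small $\delta$.
\end{proof}

\subsection{The Fourier transform along the defect}

On functions with $f(\bb+(1,0))=zf(\bb)$ the operator $K$ acts by a banded block matrix $K(z)$ with blocks indexed by $y,y'\in\Z$. The operator $\tilde K$ acts by $K(z)+V(z)$, where $V(z)$ is supported in a fixed square $|y|,|y'|\le y_0$. If $P(z,\cdot)$ has no zeros on $|w|=\rho$, put
$$
G(z,\rho)_{y,y'}=\oint_{|w|=\rho}K(z,w)^{-1}w^{y-y'}\frac{dw}{2\pi\ii w},
\qquad D=\det(1+VG).
$$
The determinant has finite size. Both $G$ and $D$ are holomorphic in $z$ and locally constant in $\rho$. If $D\ne0$, set
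\begin{equation}
\label{eq:A}
A=(1+VG)^{-1}V,\qquad \tilde G=G-GAG .
\end{equation}
Then $A$ is supported in the same square as $V$, and $(K(z)+V)\tilde G=1$. We omit $\rho$ from the notation when $\rho=1$.

On the unit circle $G(z)$ jumps at the Fermi points. Let $z_*$ be one of them and let $J=\{j:z_j=z_*\}$. Choose $\rho_-<1<\rho_+$ close to $1$. For $z$ in a small disc around $z_*$, the zeros of $P(z,\cdot)$ in $\rho_-\le|w|\le\rho_+$ are the $w_j(z)$ with $j\in J$. Extend $u_j,v_j$ to the sequences $u_{j,y}=w_j(z)^yu_j(z)$ and $v_{j,y}=w_j(z)^{-y}v_j(z)$. For $S\subset J$ put
$$G^S(z)=G(z,\rho_-)+\sum_{j\in S}u_jv_j,$$
and define $D^S$ and $A^S$ from $G^S$ as above. The residue theorem gives $G^J=G(z,\rho_+)$. Comparing with $G^\emptyset$ for $y\ge y'$ and with $G^J$ for $y<y'$, we get
\begin{equation}
\label{eq:GS}
G^S_{y,y'}=\sum_{j\in J}(\one_{j\in S}-\one_{y<y'})\,u_{j,y}v_{j,y'}+O(e^{-c|y-y'|}),
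\end{equation}
where the error is holomorphic and the bound is uniform on the disc. Since
\begin{equation}
\label{eq:branch}
w_j(z_*e^{\ii\theta})=w_j\exp(\ii\tau_j\theta+O(\theta^2)),
\end{equation}
we have $G(z_*e^{\ii\theta})=G^S(z_*e^{\ii\theta})$ with $S=J\cap\{1\}$ for small $\theta>0$, and with $S=J\cap\{2\}$ for small $\theta<0$.

We also need the models with period lattice $\Z\times M\Z$, without a defect and with one defect per period. Let $K_M(z,\eta)$ and $K_M(z,\eta)+V(z)$ be their Kasteleyn matrices with multipliers $(z,\eta)$, indexed by $-M/2<y\le M/2$. Let $P_M$ and $\tilde P_M$ be their determinants. The finite Fourier transform gives
\begin{gather}
\label{eq:PM}
P_M(z,\eta)=\prod_{w^M=\eta}P(z,w),\qquad \frac{\tilde P_M}{P_M}=\det(1+VK_M^{-1}),\\
\label{eq:KM}
K_M(z,\eta)^{-1}_{y,y'}=\frac1M\sum_{w^M=\eta}K(z,w)^{-1}w^{y-y'}
=\sum_{m\in\Z}G(z,|\eta|^{1/M})_{y+mM,y'}\,\eta^{-m}.
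\end{gather}

\subsection{The absence of bound states}

\begin{proposition}
\label{prop:nozero}
Let $|z_0|=1$. Then $D(z_0,\rho)$ is defined and nonzero for all $\rho\ne1$ sufficiently close to $1$.
\end{proposition}

\begin{proof}
By \eqref{eq:branch}, for such $\rho$ the polynomial $P$ has exactly two zeros on the torus $|z|=1$, $|w|=\rho$, one on each branch. Their $z$-coordinates are a point $\hat z$ and its conjugate, where $\hat z$ is close to $z_1$ but different from it. So $\hat z$ is non-real and is neither $z_0$ nor $\bar z_0$. As $z$ passes $\hat z$ along the unit circle, exactly one root of $P(z,\cdot)$ crosses $|w|=\rho$. Moreover $|P|$ is at least a constant times the distance to the two zeros, so $K(z,w)^{-1}$ is integrable on this torus. Fix $\rho$. By \eqref{eq:PM} and \eqref{eq:KM},
\begin{equation}
\label{eq:ratio}
\tilde P_M(z,\eta)/P_M(z,\eta)\longrightarrow D(z,\rho)\qquad(M\to\infty),
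\end{equation}
uniformly in $|\eta|=\rho^M$ and locally uniformly in those complex $z$ where $D(z,\rho)$ is defined.

First we show that $D(\cdot,\rho)$ does not vanish identically on any arc of the unit circle. Consider $\log|\tilde P_M/P_M|$ on the torus $|z|=1$, $|\eta|=\rho^M$. By (c), its mean is bounded below uniformly in $M$. Its positive part is at most $C\sum_{|y|,|y'|\le y_0}\|(K_M^{-1})_{y,y'}\|$. By the first equality in \eqref{eq:KM}, the mean of this sum is at most a constant times the mean of $\|K(z,w)^{-1}\|$ over $|z|=1$, $|w|=\rho$. Hence the negative part has bounded mean too. If $D$ vanished on an arc, \eqref{eq:ratio} would make that mean tend to infinity.

Now suppose that $D(z_0,\rho)=0$. By Hurwitz's theorem there are $z^{[M]}\to z_0$ with $\tilde P_M(z^{[M]},\rho^M)=0$. Let $r_M=|z^{[M]}|$. Choose a short closed arc $I$ of the unit circle around $\hat z$, disjoint from $\R$, such that $z_0\notin I\cup\bar I$ and $D(\cdot,\rho)\ne0$ at the endpoints $a,b$ of $I$. The winding numbers of $P(a,\cdot)$ and $P(b,\cdot)$ along $|w|=\rho$ differ by one. By \eqref{eq:PM} and \eqref{eq:ratio}, for large $M$ they equal the winding numbers of $\tilde P_M(r_Ma,\cdot)$ and $\tilde P_M(r_Mb,\cdot)$ along $|\eta|=\rho^M$.

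Therefore $\tilde P_M$ has a zero with $z\in r_MI$ and $|\eta|=\rho^M$. Its conjugate is a second zero on the torus $|z|=r_M$, $|\eta|=\rho^M$, and $(z^{[M]},\rho^M)$ is a third. This contradicts (a), applied to $\tilde P_M$.
\end{proof}

In particular $D(z)\ne0$ on the unit circle away from the Fermi points, and at a Fermi point $D^\emptyset(z_*)\ne0$ and $D^J(z_*)\ne0$.

\subsection{The transmission coefficient}

At a Fermi point put $t^S_{jk}=v_jA^Su_k$ for $j,k\in J$. For $l\in J\setminus S$ we have $1+VG^{S\cup\{l\}}=(1+VG^S)(1+A^Su_lv_l)$. Hence, whenever the terms are defined,
\begin{equation}
\label{eq:update}
D^{S\cup\{l\}}=D^S(1+t^S_{ll}),\qquad
t^{S\cup\{l\}}_{jk}=t^S_{jk}-\frac{t^S_{jl}\,t^S_{lk}}{1+t^S_{ll}} .
\end{equation}

\begin{definition}
\label{def:T}
Let $\alpha=1+t^\emptyset_{11}$. Let $\beta=t^\emptyset_{12}$ if the defect is resonant, and $\beta=0$ otherwise. Put $\Delta=|\alpha|^2-|\beta|^2$. The transmission coefficient of the defect is $T=\Delta/|\alpha|^2$.
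\end{definition}

Complex conjugation gives $1+t^\emptyset_{22}=\bar\alpha$. In the non-resonant case $\alpha=D^J(z_1)/D^\emptyset(z_1)\ne0$, so $T=1$.

In the resonant case $z_*=\pm1$, $t^\emptyset_{21}=\bar\beta$ and $D^J/D^\emptyset=\det(1+t^\emptyset)=\Delta$. The numbers $D^\emptyset(z_*)$ and $D^J(z_*)$ are real. By Proposition \ref{prop:nozero} they do not vanish for any of the defects $(1-t)\nu+t\tilde\nu$, $0\le t\le1$, and they equal $1$ at $t=0$. So they are positive. Thus $|\alpha|^2\ge\Delta>0$, and
\begin{equation}
\label{eq:T}
T=\frac{D^\emptyset(z_*)\,D^{\{1,2\}}(z_*)}{|D^{\{1\}}(z_*)|^2}\in(0,1].
\end{equation}
In both cases all the $D^S(z_*)$ are nonzero.

\subsection{The limit of the torus measures}

It follows that $A(z)$ and its derivative are bounded on the unit circle with the Fermi points removed. Let $d(z)$ be the distance to the Fermi points. By \eqref{eq:GS} and \eqref{eq:branch} near those points, and by exponential decay elsewhere,
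$$\|G(z)_{y,y'}\|+\frac{\|\partial_zG(z)_{y,y'}\|}{1+|y-y'|}\le Ce^{-c\,d(z)|y-y'|}.$$
The matrix $GAG$ satisfies the same bound with $|y|+|y'|$ in place of $|y-y'|$. So, as a function on the circle, $\tilde G(z)_{y,y'}$ has uniformly bounded supremum and total variation, and its $L^1$ norm is at most $C/(1+|y-y'|)$. For $\bb$ in the cell $(x,y)$ and $\ww$ in the cell $(x',y')$ define
\begin{equation}
\label{eq:Kinv}
\tilde K^{-1}(\bb,\ww)=\oint_{|z|=1}\bigl(\tilde G(z)_{y,y'}\bigr)_{\bb\ww}\,z^{x-x'}\frac{dz}{2\pi\ii z}.
\end{equation}
The bounds on the total variation and on the $L^1$ norm give
\begin{equation}
\label{eq:decay}
|\tilde K^{-1}(\bb,\ww)|\le\frac C{1+|x-x'|+|y-y'|}.
\end{equation}

Fix distinct edges $e_i=\ww_i\bb_i$, $1\le i\le n$, and let $p=\det[\tilde K(\ww_i,\bb_i)\tilde K^{-1}(\bb_i,\ww_l)]_{i,l}$. We compare $p$ with $\mu_{N,M}(e_1,\dots,e_n)$. In the rest of this subsection $o(1)$ refers to $M\to\infty$ with $N$ fixed, and the constants in the bounds do not depend on $N$.

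For $\xi=\pm1$ let $d_M(\eta)=\prod_{z^N=\xi}\tilde P_M(z,\eta)$. This is the Kasteleyn determinant of the torus with twists $(\xi,\eta)$. Let $a_M(\eta)$ be the part of its expansion coming from covers which contain all the $e_i$. If $Z$ is the partition function, Kasteleyn's formula reads
\begin{equation}
\label{eq:four}
Z=\frac12\sum_{\xi,\eta=\pm1}\pm d_M,\qquad Z\mu_{N,M}(e_1,\dots,e_n)=\frac12\sum_{\xi,\eta=\pm1}\pm a_M,
\end{equation}
with the same signs in both sums. The ratio $a_M/d_M$ is obtained from $p$ by replacing the integral \eqref{eq:Kinv} with the average of $(K_M+V)^{-1}z^{x-x'}$ over $z^N=\xi$.

Since $d_M$ may vanish at $\eta=\pm1$, we work first on the circles $|\eta|=R^{\pm1}$. There \eqref{eq:KM} gives $K_M^{-1}=G(z)+o(1)$ entrywise if $z$ is not a Fermi point. At a Fermi point, \eqref{eq:KM} and \eqref{eq:GS} give $K_M^{-1}=G^S(z)+O(1/R)+o(1)$, with $S=J$ on the outer circle and $S=\emptyset$ on the inner one. Fix $R$ large. Then at the Fermi points $\det(1+VK_M^{-1})$ is close to $D^S\ne0$, and the entries of $(K_M+V)^{-1}$ are bounded. The remaining $z$ form a Riemann sum, missing at most two terms, for a function of bounded variation. So on both circles
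$$a_M/d_M=p+O(1/N)+o(1).$$

Factoring $P(z,\cdot)$ shows that $P_M(z,\eta)$ is a monomial in $\eta$ times $(1+o(1))\prod_{j:z_j=z}(\eta-w_j^M)$. There are at most two such linear factors in all. Hence there are $c_M\neq0$ and $m\in\Z$ such that, for large $M$,
$$|\eta^{-m}d_M-c_M|\le|c_M|/2\ \text{ on }|\eta|=R,\qquad|\eta^{-m}d_M|\le C|c_M|\ \text{ on }|\eta|=1/R.$$
The coefficient of $\eta^m$ in $d_M$ has modulus at least $|c_M|/2$ and at most $Z$, so $|c_M|\le2Z$. The maximum principle for $\eta^{-m}(a_M-pd_M)$ now gives $|a_M-pd_M|\le(C/N+o(1))Z$ at $\eta=\pm1$. Together with \eqref{eq:four}, this proves the following.

\begin{theorem}
\label{thm:measure}
For every line defect in a liquid dimer model there is a Gibbs measure $\mu$ for the weights $\tilde\nu$ such that, for distinct edges $e_i=\ww_i\bb_i$,
$$\mu(e_1,\dots,e_n)=\det\bigl[\tilde K(\ww_i,\bb_i)\tilde K^{-1}(\bb_i,\ww_l)\bigr]_{i,l=1}^n,$$
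with $\tilde K^{-1}$ given by \eqref{eq:Kinv}, and
$$\limsup_{M\to\infty}|\mu_{N,M}(e_1,\dots,e_n)-\mu(e_1,\dots,e_n)|=O(1/N).$$
\end{theorem}

\begin{remark}
\label{rem:slope}
Resonance is a condition on the slope. Without the defect, the mean change of the uncentered height over $(1,0)$, measured from a periodic reference cover, differs by an integer from the mean of $\tr(K^{-1}w\partial_wK)$ over the unit torus. The latter is the average over $|z|=1$ of the winding number of $P(z,\cdot)$ along $|w|=1$. This winding number jumps by $+1$ at $z_1$ and by $-1$ at $z_2$. So the mean height change is an integer exactly when $z_1=z_2$.
\end{remark}

\subsection{The leading term away from the defect}

Extend $u_j(z_j)$ and $v_j(z_j)$ to functions $u_j(\bb)$ and $v_j(\ww)$ on $\Gamma$, with multipliers $(z_j,w_j)$ and $(z_j^{-1},w_j^{-1})$. Then $Ku_j=0$ and $v_jK=0$. Define
\begin{align*}
B^{++}&=\begin{pmatrix}1&-\beta/\alpha\\-\bar\beta/\bar\alpha&1\end{pmatrix},&
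B^{+-}&=\diag(1/\alpha,\,1/\bar\alpha),\\
B^{--}&=\begin{pmatrix}1&\beta/\bar\alpha\\\bar\beta/\alpha&1\end{pmatrix},&
B^{-+}&=\diag(\Delta/\bar\alpha,\,\Delta/\alpha).
\end{align*}

\begin{proposition}
\label{prop:asymp}
Let $\bb,\ww$ lie in the cells $\zeta=x+\tau y$, $\zeta'=x'+\tau y'$, and let $s,s'$ be the signs of $y,y'$. Fix $\delta>0$. As $L\to\infty$, uniformly over $|\zeta|,|\zeta'|\le L$ and $|y|,|y'|,|y-y'|\ge\delta L$,
$$\tilde K^{-1}(\bb,\ww)=\frac{\ii}{2\pi}\sum_{j,k=1}^2\frac{\sigma_kB^{ss'}_{jk}\,u_j(\bb)v_k(\ww)}{\zeta^{(j)}-\zeta'^{(k)}}+o(1/L).$$
\end{proposition}

\begin{proof}
Outside small neighborhoods of the Fermi points the integrand in \eqref{eq:Kinv} is exponentially small. Near $z_*$, by \eqref{eq:A} and \eqref{eq:GS}, the block $\tilde G_{y,y'}$ equals $\sum_{j,k\in J}c^S_{jk}u_{j,y}v_{k,y'}$ up to an exponentially small error, where
$$c^S_{jk}=\delta_{jk}(\one_{j\in S}-\one_{y<y'})-(\one_{j\in S}-\one_{y<0})(\one_{k\in S}-\one_{y'>0})\,v_jA^Su_k .$$
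At $z=z_*e^{\ii\theta}$ each resulting term is $O(e^{-c\delta L|\theta|})$. Rescale $\theta$ by $L$ and use \eqref{eq:branch} and dominated convergence. The integral of $e^{\ii\theta a}$ is $\ii/a$ over $\theta>0$ if $\Im a>0$, and $-\ii/a$ over $\theta<0$ if $\Im a<0$. We obtain the stated formula with
$$\sigma_kB_{jk}^{ss'}=c^{J\cap\{1\}}_{jk}(z_*)-c^{J\cap\{2\}}_{jk}(z_*)$$
if $z_j=z_k=z_*$, and with coefficient $0$ if $z_j\ne z_k$. In the resonant case \eqref{eq:update} gives
$$t^{\{1\}}=\frac1\alpha\begin{pmatrix}\alpha-1&\beta\\\bar\beta&\Delta-\alpha\end{pmatrix},\qquad
t^{\{2\}}=\frac1{\bar\alpha}\begin{pmatrix}\Delta-\bar\alpha&\beta\\\bar\beta&\bar\alpha-1\end{pmatrix}.$$
In the non-resonant case $t^\emptyset_{11}=\alpha-1$ and $t^{\{1\}}_{11}=1-1/\alpha$, with the conjugate values at $z_2$. In both cases substitution gives the four matrices above.
\end{proof}

These coefficients factor through a two-dimensional space. Put
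$$\mathcal S=\frac1\alpha\begin{pmatrix}1&-\beta\\\bar\beta&\Delta\end{pmatrix},\qquad
\mathcal S^{-1}=\frac1{\bar\alpha}\begin{pmatrix}\Delta&\beta\\-\bar\beta&1\end{pmatrix}.$$
Let $r_1^+,r_2^-$ be the columns and $\ell_1^+,\ell_2^-$ the rows of the identity matrix. Let $r_1^-,r_2^+$ be the columns of $\mathcal S$ and $\ell_1^-,\ell_2^+$ the rows of $\mathcal S^{-1}$. Then $B^{ss'}_{jk}=\ell_j^sr_k^{s'}$, and
$$r_1^-\ell_1^-=\begin{pmatrix}T&\beta/|\alpha|^2\\\bar\beta T&1-T\end{pmatrix}.$$
A diagonal change of basis turns this matrix into $\Pi_-$ and preserves $r_1^+\ell_1^+=\Pi_+$. In the new basis
\begin{equation}
\label{eq:factor}
B^{ss'}_{jk}=\ell_j^s\,r_k^{s'},\qquad r_j^s\,\ell_j^s=E_j^s .
\end{equation}

\section{The height function in the plane and along the defect}

\subsection{Cumulants of height increments}

For edges $e_i=\ww_i\bb_i$, not necessarily distinct, put
$$\mathcal K_{il}=\tilde K(\ww_i,\bb_i)\tilde K^{-1}(\bb_i,\ww_l)-\one_{i>l}\one_{e_i=e_l}.$$
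Then $\mathbb E\prod_i\one_{e_i}=\det\mathcal K$. Indeed, if $i<l$ are consecutive occurrences of an edge, row $i$ minus row $l$ is the $i$th unit vector, so the index $i$ can be deleted. This applies to every subset of the indices, so the joint cumulant is
\begin{equation}
\label{eq:cum}
\kappa(\one_{e_1},\dots,\one_{e_n})=(-1)^{n-1}\sum_\varpi\prod_i\mathcal K_{i\varpi(i)} .
\end{equation}

A \emph{step} $\st$ is an oriented edge of the grid $\Z^2$. Let $\zeta(\st)$ be the coordinate of its initial point and $dh(\st)$ the increment of $h$ along it. This increment is a signed sum of boundedly many nearby centered indicators. By \eqref{eq:decay} and \eqref{eq:cum}, for $n\geq2$,
\begin{equation}
\label{eq:dom}
|\kappa(dh(\st_1),\dots,dh(\st_n))|\le C^n\sum_\varpi\prod_i\frac1{1+|\zeta(\st_i)-\zeta(\st_{\varpi(i)})|}.
\end{equation}

The flow $K(\ww,\bb)u_j(\bb)v_k(\ww)$ from white to black vertices has no divergence. Let $F_{jk}$ be its stream function on $\Z^2$, defined with the same sign rule as $h$ and with $F_{jk}(0)=0$. We claim that
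\begin{equation}
\label{eq:stream}
F_{jk}=\delta_{jk}\,\zeta^{(j)}+O(1).
\end{equation}
Translation by $p=(x,y)$ multiplies the flow by $\chi(p)=(z_j/z_k)^x(w_j/w_k)^y$, so $F_{jk}(p+q)=F_{jk}(p)+\chi(p)F_{jk}(q)$. Exchanging $p$ and $q$ gives $F_{jk}(p)(1-\chi(q))=F_{jk}(q)(1-\chi(p))$. Thus $F_{jk}$ is bounded if $\chi\not\equiv1$. If $\chi\equiv1$, it is linear, with $F_{jk}(1,0)=v_k(w\partial_wK)u_j$ and $F_{jk}(0,1)=-v_k(z\partial_zK)u_j$. Now \eqref{eq:stream} follows from \eqref{eq:flux}.

Let $\mathcal U_n\subset\C^n$ be the set where the $\Im\zeta_i$ are nonzero and pairwise distinct. Suppose that the points $\zeta_i=\eps\zeta(\st_i)$ stay in a compact subset of $\mathcal U_n$. Proposition \ref{prop:asymp} and \eqref{eq:cum} give, uniformly,
\begin{equation}
\label{eq:stepcum}
\eps^{-n}\kappa(dh(\st_1),\dots,dh(\st_n))
=\frac{-1}{(2\pi\ii)^n}\sum_{j,k\in\{1,2\}^n}\sum_\varpi\prod_i
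\frac{\sigma_{k_i}B^{s_is_{\varpi(i)}}_{j_ik_{\varpi(i)}}\,dF_{j_ik_i}(\st_i)}{\zeta_i^{(j_i)}-\zeta_{\varpi(i)}^{(k_{\varpi(i)})}}+o(1).
\end{equation}
The coefficient of $\prod_idF_{j_ik_i}$ is continuous on $\mathcal U_n$. By \eqref{eq:stream} and summation by parts, when $\eps\,dF_{jk}$ is summed against a continuous function along a grid path of length $O(1/\eps)$, it may be replaced in the limit by $\delta_{jk}\,d\zeta^{(j)}$. So only the terms with $k=j$ survive, and by \eqref{eq:factor} their products of $B$'s are the traces in \eqref{eq:Omega}. We apply this to single paths, and to the rows and columns of the grid.

For a one-form $g=g'dx+g''dy$, let $g^\eps(\st)$ be $-\eps g''(\eps\zeta(\st))$ on steps in the direction $(1,0)$, $\eps g'(\eps\zeta(\st))$ on steps in the direction $(0,1)$, and zero on other steps. We say that a grid path \emph{follows} a polygonal curve if it traces the curve at bounded distance with boundedly many steps per unit length. We have shown:

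\begin{lemma}
\label{lem:sum}
Let $\phi$ be continuous with compact support in $\mathcal U_n$, and write
$$\kappa_\phi=\phi(\eps\zeta(\st_1),\dots,\eps\zeta(\st_n))\,\kappa(dh(\st_1),\dots,dh(\st_n)).$$
If the grid paths $\gamma_i^\eps$ follow $\eps^{-1}\gamma_i$ for polygonal curves $\gamma_i$, and the $g_i$ are smooth one-forms, then
$$\sum_{\st_i\in\gamma_i^\eps}\kappa_\phi\to\int_{\gamma_1\times\dots\times\gamma_n}\phi\,\Omega_n,
\qquad\sum_{\st_1,\dots,\st_n}\kappa_\phi\prod_ig_i^\eps(\st_i)\to(\phi\,\Omega_n)(g_1,\dots,g_n).$$
\end{lemma}

\subsection{The covariance and tightness}

Here we use the coordinates $(x,y)$. Fix $R>0$, put $p_0=(3R,3R)$ and $q_0=-p_0$, and for distinct $p,q\in[-R,R]^2$ let
$$c^\eps(p,q)=\Cov\bigl(h^\eps(p)-h^\eps(p_0),\,h^\eps(q)-h^\eps(q_0)\bigr).$$
Suppose that the $x$-coordinates of $p$ and $q$ differ at least as much as the $y$-coordinates; the other case is symmetric. Move $p$ and $q$ horizontally away from each other until $|x|=2R$. Then move $p$ vertically to $y=3R$ and $q$ to $y=-3R$, and finish horizontally at $p_0$ and $q_0$. Points at arc lengths $t,t'$ on these two paths are at distance at least $c(|p-q|+t+t')$. Summing \eqref{eq:dom} along grid paths following them, we get
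\begin{equation}
\label{eq:log}
|c^\eps(p,q)|\le C_R\bigl(1+\bigl|\log|p-q|\bigr|\bigr).
\end{equation}

For almost every $(p,q)$, almost all pairs of points on the two paths lie in $\mathcal U_2$. So \eqref{eq:dom} allows us to remove the cutoff $\phi$ in Lemma \ref{lem:sum}. Since $\Omega_2=d_{\zeta_1}d_{\zeta_2}C_T$ and $C_T$ is continuous across the real line,
$$c^\eps(p,q)\to C_T(p,q)-C_T(p,q_0)-C_T(p_0,q)+C_T(p_0,q_0).$$
Test forms have integral zero, so \eqref{eq:log} and dominated convergence give
$$\Cov(h^\eps(f_1),h^\eps(f_2))\to\iint C_T\,f_1f_2 .$$

Normalize $h^\eps$ to have average zero on the unit square. Its covariance is then a combination of averages of $c^\eps$, and again satisfies \eqref{eq:log}. For $0<\delta<1$, the squared $H^{-\delta}$ norm is the quadratic form of a kernel which is $O(|p-q|^{2\delta-2})$. Hence the local $H^{-\delta}$ norms of $h^\eps$ have bounded second moments. By compact embedding, the $h^\eps$ are tight in $H^{-\delta}_{\rm loc}$ for every $\delta>0$.

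\subsection{The higher cumulants and the limiting field}

Let $f=dg$. Stokes' theorem on each cell gives
$$h^\eps(f)=\sum_{\st}\bigl(g^\eps(\st)+O(\eps^2)\bigr)\,dh(\st),$$
where the sum is over steps in a disc of radius $O(1/\eps)$. By \eqref{eq:dom}, the terms of the resulting sum for $\kappa(h^\eps(f_1),\dots,h^\eps(f_n))$ are dominated, cell by cell, by the integral of
$$C^n\sum_\varpi\prod_i|\zeta_i-\zeta_{\varpi(i)}|^{-1}$$
over the $n$th power of a fixed disc. The operator with kernel $|\zeta-\zeta'|^{-1}$ on a disc is bounded on $L^\infty$. The kernel of its square has a logarithmic singularity, and that of its cube is bounded. So for $n\ge3$ the integral is at most $C^nn!$, with a new constant $C$. We may therefore drop the $O(\eps^2)$ terms and remove the cutoff in Lemma \ref{lem:sum}, obtaining
$$\kappa(h^\eps(f_1),\dots,h^\eps(f_n))\to\Omega_n(g_1,\dots,g_n).$$
By the bound $C^nn!$, the limiting moments of $h^\eps(f)$ determine a unique law. Linearity in $f$ and tightness now give convergence of the field.

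To decide when the limit is Gaussian we use the identity, familiar from \cite{Ken01},
\begin{equation}
\label{eq:cyclic}
\sum_\varpi\prod_i\frac1{\xi_i-\xi_{\varpi(i)}}=0\qquad(n\ge3).
\end{equation}
It holds because inserting $\xi_n$ between consecutive points $\xi,\xi'$ of a cycle multiplies the product by $(\xi_n-\xi')^{-1}-(\xi_n-\xi)^{-1}$, and these factors sum to zero around the cycle.

If $T=1$, the trace in \eqref{eq:Omega} is $1$ when all the $j_i$ agree and $0$ otherwise, so $\Omega_n=0$ for $n\ge3$. For general $T$ take $\zeta_1,\zeta_2$ above the real line and $\zeta_3,\zeta_4$ below it. When all $j_i=1$, the trace is $T^2$ for the two cycles alternating between the half-planes and $T$ for the other four. By \eqref{eq:cyclic}, the coefficient of $d\zeta_1d\zeta_2d\zeta_3d\zeta_4$ in $\Omega_4$ is
$$\frac{T(1-T)}{8\pi^4(\zeta_1-\zeta_3)(\zeta_1-\zeta_4)(\zeta_2-\zeta_3)(\zeta_2-\zeta_4)}.$$
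Extend the cumulants multilinearly to complex forms, and let $g_i$ be $d\bar\zeta$ times a narrow bump at $\zeta_i$. Only this coefficient contributes, so the fourth cumulant is nonzero for $T<1$. We have proved the following theorem.

\begin{theorem}
\label{thm:main}
Consider a periodic planar bipartite dimer model in a liquid phase, with an arbitrary line defect. Let $T\in(0,1]$ be its transmission coefficient, which is $1$ for a non-resonant defect and is given by \eqref{eq:T} for a resonant one. Under $\mu$, as $\eps\to0$, the field $h^\eps$ converges in law in $H^{-\delta}_{\rm loc}(\C)$ modulo constants, for every $\delta>0$. The limit $\Phi_T$ depends only on $T$. It is the centered field determined by
$$\Cov(\Phi_T(f_1),\Phi_T(f_2))=\iint C_T\,f_1f_2,\qquad
\kappa(\Phi_T(dg_1),\dots,\Phi_T(dg_n))=\Omega_n(g_1,\dots,g_n)$$
for $n\ge3$, and all joint moments converge. The field $\Phi_1$ is the Gaussian free field. For $T<1$ the field $\Phi_T$ is not Gaussian.
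\end{theorem}

\begin{remark}
The form $\prod_id\xi_i/(\xi_i-\xi_{\varpi(i)})$ is M\"obius invariant. Maps in $PSL_2(\R)$ also commute with conjugation, preserve both half-planes, and change $C_T$ only by functions of one variable. Hence $\Phi_T$, tested away from the pole of the map, is invariant under $PSL_2(\R)$.
\end{remark}

\begin{remark}
Formula \eqref{eq:Omega} gives the current correlations of a two-component free fermion which is rotated by a fixed angle on crossing the real line. This is the form of the solution of the critical boundary sine-Gordon theory in \cite{CKLM,PT}, and it is in this sense that Theorem \ref{thm:main} confirms the prediction. We make no use of a path integral for that theory.
\end{remark}

\subsection{Height differences along the defect}

Let $H_L=h(L,0)-h(0,0)$ and fix $n\ge2$. Choose distinct angles $\varphi_1,\dots,\varphi_n\in(0,\pi/2)$. In the $n$th cumulant $\kappa_n(H_L)$, compute the $i$th copy of $H_L$ along a grid path following the two equal sides of the isosceles triangle with base $[0,L]$ and base angle $\varphi_i$ in the upper half of the $\zeta$-plane.

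For a step $\st_i$ of the $i$th path let $\lambda_i=\log(1+\mathrm{dist}(\zeta(\st_i),\{0,L\}))$. For $i\ne l$ we have $1+|\zeta(\st_i)-\zeta(\st_l)|\ge c(e^{\lambda_i}+e^{\lambda_l})$. So by \eqref{eq:dom} the sum is dominated by the measure
\begin{equation}
\label{eq:fan}
C\sum_\varpi\prod_ie^{-|\lambda_i-\lambda_{\varpi(i)}|/2}\,d\lambda_i .
\end{equation}
If some steps lie on left sides of the triangles and others on right sides, then some pair $\st_i,\st_{\varpi(i)}$ is at distance at least $cL$. Its factor in \eqref{eq:fan} can be replaced by $e^{(\lambda_i+\lambda_{\varpi(i)})/2}/L$, so these terms contribute $O(1)$.

Split the terms with all steps on left sides by a continuous partition of unity in $\lambda_1$, consisting of the integer translates of one compactly supported function. By \eqref{eq:fan} the pieces are uniformly bounded. Apply Lemma \ref{lem:sum} with $\eps=e^{-m}$ to the $m$th piece, removing the cutoff by \eqref{eq:fan}. As $m\to\infty$ and $\log L-m\to\infty$, this piece tends to the integral $I_n$ of $\Omega_n$ over the rays $\zeta_i=e^{\lambda_i+\ii\varphi_i}$, taken per unit length in $\lambda_1$. Thus the left sides contribute $(I_n+o(1))\log L$. The right sides give the same expression with the angles $\pi-\varphi_i$ and a factor $(-1)^n$.

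We compute $I_n$ for any distinct angles in $(0,\pi)$. For $a=(i,j)$ put $\psi_a=\sigma_j\varphi_i$, $\ell_a=\ell_j^+$ and $r_a=r_j^+$. With $a_i=(i,j_i)$ we have $\xi_i=e^{\lambda_i+\ii\psi_{a_i}}$ and
$$\prod_i\frac{d\xi_i}{2\pi\ii(\xi_i-\xi_{\varpi(i)})}=\prod_i\frac{d\lambda_i}{4\pi\ii\sinh\frac12\bigl(\lambda_i-\lambda_{\varpi(i)}+\ii(\psi_{a_i}-\psi_{a_{\varpi(i)}})\bigr)}.$$
Shifting the contour in the Fourier transform of $1/\cosh$ gives, for $0<|\psi|<2\pi$,
$$\int_\R\frac{e^{-\ii\omega\lambda}\,d\lambda}{4\pi\ii\sinh\frac12(\lambda+\ii\psi)}=e^{-\omega\psi}(q-\one_{\psi>0}),\qquad q=\frac1{1+e^{2\pi\omega}} .$$
The factors $e^{-\omega\psi}$ cancel around a cycle. Introduce the $2n\times2n$ matrices
$$\mathcal M_{ab}=\ell_ar_b\,(q-\one_{\psi_a>\psi_b}),\qquad\Theta=\diag(\sigma_jt_i)_{(i,j)},$$
with formal variables $t_i$. By \eqref{eq:factor} and the expansion of $\log\det$ in traces, $I_n$ is the integral against $d\omega/2\pi$ of the coefficient of $t_1\cdots t_n$ in $\log\det(1-\Theta\mathcal M)$.

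Write $\mathcal M=q\,\ell r-\mathcal N$, where $\ell$ has rows $\ell_a$, $r$ has columns $r_a$, and $\mathcal N$ is strictly triangular in the order of the $\psi_a$. Expanding the geometric series shows that
$$r(1+\Theta\mathcal N)^{-1}\Theta\ell=1-Y,\qquad Y=\prod_a(1-\Theta_{aa}r_a\ell_a),$$
where the product is in decreasing order of $\psi_a$. Hence $\det(1-\Theta\mathcal M)$ equals the $2\times2$ determinant $\det(1-q+qY)$. Modulo the squares $t_i^2$ we have $Y=e^{-t\Pi_+}e^{t(1-\Pi_-)}$, with $t=\sum t_i$. This matrix has determinant $1$ and trace $2+4T\sinh^2(t/2)$. Therefore $I_n$ is the $n$th derivative at $t=0$ of
$$\int_\R\log\Bigl(1+\frac{T\sinh^2(t/2)}{\cosh^2\pi\omega}\Bigr)\frac{d\omega}{2\pi}
=\frac1{\pi^2}\arcsinh^2\bigl(\sqrt T\sinh(t/2)\bigr).$$
We used $\int_\R\log(1+\sinh^2b/\cosh^2x)\,dx=2b^2$, which follows by differentiating in $b$. The answer does not depend on the angles and vanishes for odd $n$, so the two endpoints contribute equally. This gives our last general result.

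\begin{theorem}
\label{thm:line}
In the setting of Theorem \ref{thm:main}, for every $n\ge2$ the $n$th cumulant of $h(L,0)-h(0,0)$ is $(c_n+o(1))\log L$ as $L\to\infty$, where
$$\sum_{n\ge2}c_n\frac{t^n}{n!}=\frac2{\pi^2}\arcsinh^2\Bigl(\sqrt T\sinh\frac t2\Bigr).$$
In particular $c_2=T/\pi^2$ and $c_4=T(1-T)/\pi^2$.
\end{theorem}

\begin{remark}
The same generating function is known in physics for the equilibrium charge fluctuations through a quantum point contact at zero temperature; see \cite{LLL,MA}.
\end{remark}

\section{Reflecting defects}
\label{sec:examples}

\subsection{Generic resonant defects}

Assume that $z_1=z_2$. By \eqref{eq:flux} there is an edge $e=\ww\bb$ with $v_1(\ww)u_1(\bb)\ne0$. Multiply by $a\neq1$ the weights of $e$ and of its translates along the defect. Then $V$ has rank one, so $A^\emptyset=V/D^\emptyset$ and
$$\beta=(a-1)K(\ww,\bb)\,v_1(\ww)\overline{u_1(\bb)}/D^\emptyset\ne0 .$$
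Thus $T<1$ for every $a\ne1$. Now let the weights vary freely in a fixed strip containing a translate of every edge. Then $\beta$ is a rational function of these weights which is not identically zero. Hence $T<1$ outside a proper real algebraic set of defects.

\subsection{Domino tilings}

Take the uniform square lattice with period vectors $(2,0)$ and $(1,1)$. The fundamental domain consists of a white vertex and its right neighbor, and $y$ is the row number. Give a minus sign to the edge on the left of each white vertex. Then
$$P(z,w)=1-z^{-1}+z^{-1}w+w^{-1}.$$
Its zeros on the unit torus are $(1,\pm\ii)$. We have $w_1=\ii$ and $\tau=(1+\ii)/2$, so $2\zeta$ is the usual complex coordinate.

Give weight $a$ to all vertical edges between the rows $0$ and $1$. This defect is resonant. At $z=1$, restricted to $y,y'\in\{0,1\}$,
$$V=(a-1)\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
G^\emptyset=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
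G^{\{1\}}=\frac12\begin{pmatrix}-\ii&1\\1&-\ii\end{pmatrix},\quad
G^{\{1,2\}}=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$
So $D^\emptyset=D^{\{1,2\}}=a$ and $D^{\{1\}}=(1+a^2)/2$, and \eqref{eq:T} yields the following.

\begin{theorem}
For domino tilings of the plane with weight $a>0$ on each domino crossing a fixed grid line, Theorems \ref{thm:main} and \ref{thm:line} hold with
$$T=\frac{4a^2}{(1+a^2)^2}.$$
The limit of the height function is non-Gaussian for every $a\ne1$. Every $\Phi_T$ with $0<T\le1$ arises in this way.
\end{theorem}

\end{document}
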